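\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\Cy}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\Y}{\mathcal Y}
\newcommand{\F}{\mathcal F}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\title{Family Floer Mirrors of Hitchin Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the family Floer mirror of the $SL_2$ Hitchin fibration of a compact Riemann surface of genus at least three. It is an open analytic subspace of the $PGL_2$ character variety over the Novikov field. The dual torus fibration sends a representation to the Hopf differential of its equivariant harmonic map to a tree. We also compute the open Gromov--Witten invariants of the Hitchin fibres: they count saddle connections and cylinders.
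\end{abstract}

\tableofcontents

\section{Introduction}

The Strominger--Yau--Zaslow (SYZ) conjecture describes the mirror of a Calabi--Yau manifold as the dual of a special Lagrangian torus fibration, with a complex structure corrected by holomorphic discs. Hitchin systems \cite{H87} supply such fibrations in arbitrarily high dimension. Hausel--Thaddeus \cite{HT} and Donagi--Pantev \cite{DP} proved that the smooth Hitchin fibres of Langlands dual groups are dual tori. This is the duality before corrections. The corrected mirror is expected to be the character variety of the dual group \cite{KW}.

Family Floer theory, proposed by Fukaya and developed in \cite{Fu,Tu,Ab,Yu}, carries out the corrections and produces an analytic space over the Novikov field $\Lambda$. To identify this space one has to control all the discs. Cheung--Lin \cite{CL} did so for three hyperK\"ahler surfaces with five, six and eight walls, and found the cluster varieties of type $A_2$, $B_2$ and $G_2$. They left open the geometries with dense walls. Other results in real dimension four include \cite{Lin,BCHL,Gr}. Explicit examples in higher dimension are in \cite{Yu2,YY}.

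For Hitchin systems, Kontsevich--Soibelman \cite{KS13} proposed that the discs are counted by Donaldson--Thomas invariants, and that the corrected mirror is a character variety; see also Lu \cite{Lu} and Bousseau \cite{Bo}. For $SL_2$ these Donaldson--Thomas invariants are known to count finite trajectories of quadratic differentials \cite{GMN,BS,Ha}. Nho \cite{Nho} related such trajectories to the Floer theory of spectral curves in the cotangent bundle of the curve. To our knowledge, the discs in the Hitchin moduli space of a closed curve have not been counted before. The expected dictionary is as follows.

\begin{center}
\begin{tabular}{|l|l|}\hline
\textbf{Family Floer SYZ} & \textbf{Character variety}\\\hline
Hitchin fibre over $q$ with a local system & Rank one local system on the spectral curve\\\hline
Walls of Maslov index zero discs & Horizontal saddle connections of $q$\\\hline
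Chart of the mirror & Non-abelianization map\\\hline
Wall-crossing transformation & Jump of the spectral network\\\hline
Dual torus fibration & Hopf differential of a harmonic map\\\hline
\end{tabular}
\end{center}

We prove this dictionary for $SL_2$. Let $C$ be a compact Riemann surface of genus $g\geq3$. Let $M$ be Hitchin's moduli space of trace-free rank two Higgs bundles with fixed determinant of odd degree. After hyperK\"ahler rotation, the Hitchin map $M\to B=H^0(C,K_C^2)$ is a special Lagrangian fibration. Its fibres are smooth over the set $B_0$ of differentials with simple zeros. Let $\check\pi:\check X\to B_0$ be its family Floer mirror, and put
\[
\Y=\Hom(\pi_1(C),PGL_2)/\!\!/PGL_2 .
\]

\begin{thm}\label{main}
There is an open embedding of $\Lambda$-analytic spaces $\Psi:\check X\hookrightarrow\Y^{an}$. For every $\xi\in\check X$, the representation $\Psi(\xi)$ has a unique equivariant harmonic map from $\widetilde C$ to the Berkovich tree of $PGL_2$. The Hopf differential of this map is $\check\pi(\xi)$.
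\end{thm}

The wall-crossing transformations are explicit. We write them with the notation of Section \ref{qd}.

\begin{thm}\label{discs}
Let $q\in B_0$, and suppose that the classes with real period form a lattice of rank one. Then the Floer wall-crossing transformation at $q$ is
\[
X_a\longmapsto X_a\prod_{e}(1+X_{\gamma_e})^{\langle a,\gamma_e\rangle}\prod_{\delta}(1-X_\delta)^{-2\langle a,\delta\rangle}.
\]
Here $e$ runs over the horizontal saddle connections of $q$ with distinct endpoints, and $\delta$ over the classes of its horizontal cylinders.
\end{thm}

In the normalization of \cite{Lin,CL}, a saddle connection thus contributes $(-1)^{d-1}/d^2$ to the open Gromov--Witten invariant $\tilde\Omega(d\gamma_e)$, and a cylinder contributes $2/d^2$ to $\tilde\Omega(d\delta)$. These are the BPS numbers $1$ and $-2$ of \cite{GMN,BS}. The fibres have real dimension $6g-6$ and the walls are dense. No large complex structure limit is taken.

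We sketch the proof. The symplectic form on $M$ does not depend on the complex structure of $C$, so we let $C$ vary. The real and imaginary parts of the periods then become independent coordinates. The imaginary parts locate the walls and the real parts are the areas. If $q$ has no saddle connection, we push the area of a disc to zero without leaving its wall, so the wall is trivial. If $q$ has one saddle connection, we push it to a nodal fibre and count the smallest discs. Their multiple covers are then forced by the pentagon identity. Cylinders are reduced to saddle connections by shrinking their height. In particular, we never use Floer theory near the deeper strata of the discriminant.

Moving the central charge along a wall is an idea of Kontsevich--Soibelman \cite{KS20}. The deformations we need are found by Sullivan's duality argument \cite{Su}, as in Minsky--Weiss \cite{MW}. Shrinking cylinders follows Bridgeland--Smith \cite{BS}. The charts on $\Y$ are a Novikov version of spectral networks \cite{GMN2} and of shear-bend coordinates \cite{Bon,Fe}. Their relation with harmonic maps follows the picture of \cite{Wo,KNPS}. The foundations of Floer theory are quoted, in the form of Theorem \ref{floer}.

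\subsection{Structure}
Section \ref{Bside} constructs the charts on the character variety. Section \ref{setup} describes the Hitchin fibration. Section \ref{floersec} recalls the family Floer mirror and locates the walls. Section \ref{mirror} computes the wall-crossing transformations and proves both theorems. The appendix classifies the walls.

\section{Character Varieties and Spectral Networks}\label{Bside}

\subsection{Quadratic Differentials and Their Walls}\label{qd}

Let $S$ be the surface underlying $C$. Let $Q$ be the space of holomorphic quadratic differentials with simple zeros over the Teichm\"uller space of $S$. A point $q\in Q$ has a spectral curve $\Sigma=\{\lambda^2=q\}$, with involution $\sigma$ and ramification set $R$. Let $\Gamma$ be the anti-invariant part of $H_1(\Sigma,\Z)$, with the intersection pairing $\langle\ ,\ \rangle$. Write
\[
Z_\gamma=\int_\gamma\lambda=x(\gamma)+iy(\gamma),\qquad\gamma\in\Gamma .
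\]
The lattice $\Gamma$ has rank $6g-6$, and the periods $(x,y)$ are local coordinates on $Q$.

Trajectories, saddle connections and cylinders are always horizontal. Each zero emits three trajectories, called \emph{rays}. Let $G(q)$ be the graph of saddle connections. A saddle connection or closed trajectory $e$ has a class $\gamma_e=\tilde e-\sigma\tilde e$, oriented so that $x(\gamma_e)$ is twice its length. Suppose that $e_2$ follows $e_1$ counterclockwise at a zero. The local form $\lambda=d(w^3)$ shows that this zero contributes $+1$ to $\langle\gamma_{e_2},\gamma_{e_1}\rangle$.

\begin{definition}
We call $q$ \emph{generic} if $y(\gamma)\neq0$ for all $\gamma\ne0$. We call $q$ a \emph{wall point of class $\gamma$} if $\ker y=\Z\gamma$ and $x(\gamma)\geq0$.
\end{definition}

The next lemma is a case of the theory of Masur--Zorich \cite{MZ}. We prove it in the appendix.

\begin{lem}\label{types}
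A wall point of class $\gamma$ has one of three types.
\begin{enumerate}
\item \emph{Empty:} there is no saddle connection.
\item \emph{Simple:} there is exactly one. It has distinct endpoints and class $\gamma$.
\item \emph{Cylindrical:} there is exactly one cylinder, and $G(q)$ consists of its two disjoint boundary circles. One circle is a closed saddle connection. The other is either a closed saddle connection, or a union of two saddle connections of class $\gamma$.
\end{enumerate}
Every saddle connection and closed trajectory has class $\gamma$ or $2\gamma$.
\end{lem}

We work locally near a point $q_0\in Q$. Let $U$ be a small ball around it in period coordinates, and put $x_0=x(q_0)$. Fix a norm on $\Gamma$ and a small $c>0$, and let
\[
\Gamma_+=\{\gamma\in\Gamma:\ x_0(\gamma)\geq c\|\gamma\|\}.
\]
Let $\mathcal A$ be the ring of series $\sum a_\gamma X_\gamma$, with $a_\gamma\in\C$, supported in finitely many translates of $\Gamma_+$. They converge at every character $X$ of $\Gamma$ over a non-archimedean extension of $\Lambda$ whose valuation is close to $x_0$.

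To work \emph{modulo $E$} means to discard the monomials with $x_0(\gamma)>E$. Multiplication by a fixed series shifts $E$ by a bounded amount. We ignore such shifts, since $E$ is always arbitrary.

Define automorphisms
\[
\K_\gamma X_a=X_a(1+X_\gamma)^{\langle a,\gamma\rangle},\qquad \Cy_\delta X_a=X_a(1-X_\delta)^{-2\langle a,\delta\rangle}.
\]
They satisfy the pentagon and Kronecker identities \cite{KS08,GMN}:
\begin{align}
\K_{\gamma_1}\K_{\gamma_2}&=\K_{\gamma_2}\K_{\gamma_1+\gamma_2}\K_{\gamma_1}&&\text{if }\langle\gamma_2,\gamma_1\rangle=1,\label{pent}\\
\K_{\gamma_1}\K_{\gamma_2}&=(\K_{\gamma_2}\K_{\gamma_1+2\gamma_2}\cdots)\,\Cy_{\gamma_1+\gamma_2}\,(\cdots\K_{2\gamma_1+\gamma_2}\K_{\gamma_1})&&\text{if }\langle\gamma_2,\gamma_1\rangle=2.\label{kron}
\end{align}

\subsection{Non-Abelianization over the Novikov Field}

Let $q\in U$ be generic and let $X$ be a character of $\Gamma$. The character $b\mapsto X_{b-\sigma b}$ of $H_1(\Sigma,R)$ defines a rank one local system $\M$ on $\Sigma$, with a vector $1_p\in\M_p$ for each $p\in R$. There is a unique isomorphism $\sigma^*\M\cong\M^{-1}$ preserving these vectors. The map $b\mapsto b-\sigma b$ is onto $\Gamma$, so these data determine $X$.

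Let $s\in S$ not be a zero, and let $\tilde s$ be a lift. Identify $\M_{\tilde s}\cup\{\infty\}$ with $\M_{\sigma\tilde s}\cup\{\infty\}$ by $t\mapsto-1/t$. This gives a flat $\mathbb P^1$-bundle away from the zeros. We now modify it along the rays. Along a ray from $p$, take the sheet on which $\lambda$ is positive in the outward direction, and let $\varepsilon$ be the parallel transport of $1_p$. When a path crosses the ray counterclockwise, insert the map
\begin{equation}\label{stokes}
t\longmapsto t+\varepsilon .
\end{equation}
The monodromy around a zero becomes the third power of $t\mapsto1-1/t$, which is the identity.

The rays are dense, so we must check convergence. Fix polygonal loops generating $\pi_1(S)$ that avoid the zeros and have no horizontal side, for all $q\in U$. Trivialize $\M$ along them by fixed paths to $R$. A crossing at distance $r$ along a ray contributes a unipotent matrix with entry $\pm X_\gamma$, where
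\[
\|\gamma\|\leq c_1(r+1),\qquad x_0(\gamma)\geq r-c_1
\]
for some constant $c_1$. There are boundedly many crossings with $r$ bounded. For large $r$ we have $\gamma\in\Gamma_+$. Hence the ordered products converge in $\mathcal A$.

Now truncate the rays at length $\ell$. The truncated bundle is flat, apart from monodromy around the free ends, and this is trivial modulo $E$ for $\ell$ large. We therefore obtain a representation
\[
\rho_q:\pi_1(S)\to PGL_2(\mathcal A).
\]
For a regular function $F$ on $\Y$, put $F(q)=F(\rho_q)\in\mathcal A$.

If $q$ moves without acquiring a saddle connection of length at most $\ell$, the truncated rays move by an isotopy. So $F(q)$ is constant modulo $E$ along such a path. Short saddle connections occur on finitely many hyperplanes $\{y(\gamma)=0\}$. At a wall point $q$ of class $\gamma$ there are thus limits $F(q^\pm)\in\mathcal A$ from the sides $\pm y(\gamma)>0$. They agree if $q$ is empty. The next lemma is the flip formula of \cite{GMN}.

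\begin{lem}\label{flip}
At a simple wall point of class $\gamma$ we have $F(q^+)=\K_\gamma F(q^-)$.
\end{lem}

\begin{proof}
Draw the saddle connection $e$ from left to right, and use the sheet on which $\lambda$ is positive to the right. Modulo $E$, only the six rays from its endpoints come near $e$. Put $f=1+X_\gamma$. The two rays along $e$, crossed upwards, give
\[
N_1=\begin{pmatrix}1&\varepsilon\\0&1\end{pmatrix},\qquad N_2=\begin{pmatrix}1&0\\\varepsilon'&1\end{pmatrix},\qquad\varepsilon\varepsilon'=X_\gamma .
\]
Crossing $e$ gives $N_2N_1$ at $q^+$ and $N_1N_2$ at $q^-$. After passing the opposite zero, each of these two rays runs beside one of the four outer rays, and multiplies its entry by $f$. At $q^+$ this affects the upper left and lower right rays. At $q^-$ it affects the other two.

Let $D$ be the map $t\mapsto t/f$. Then $N_2N_1=DN_1N_2D$ in $PGL_2$. Modify $\M$ by inserting $D$ in the upward transport just below $e$ and again just above it. This multiplies $X_a$ by $f^{\langle a,\gamma\rangle}$. It multiplies the entries of the upper left and lower right rays by $f$, and those of the other two by $f^{-1}$. So the network at $q^-$ for the modified local system gives the same bundle as the network at $q^+$ for $\M$.
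\end{proof}

\subsection{Harmonic Maps to the Tree}

Let $\Bbbk$ be a complete algebraically closed extension of $\Lambda$. Let $\mathbb H$ be the Berkovich tree, whose boundary is $\mathbb P^1(\Bbbk)$. A continuous map from a Riemann surface to $\mathbb H$ is \emph{harmonic} if it pulls back germs of convex functions to subharmonic functions. Energy minimizing maps have this property.

Let $q$ be generic, and let $X\in\Hom(\Gamma,\Bbbk^\times)$ have valuation $x(q)$. Give $\M$ the norm for which the transport of $1_p$ along a path $b$ has valuation $2\re\int_b\lambda$. The unit disc of $\M_{\tilde s}$ is a point of the tree of the fibre over $s$. This defines a $\rho_q(X)$-equivariant map $\varphi:\widetilde S\to\mathbb H$.

At distance $r$ along a ray, the map \eqref{stokes} is congruent to the identity modulo $T^{2r}$, so it fixes a ball around $\varphi(s)$. This gives the local form of $\varphi$.
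\begin{itemize}
\item Near a regular point, $\varphi$ is the function $2\re\int\lambda$ with values in a geodesic.
\item Near a zero $p$, it maps the three sectors between the vertical rays to the three legs of a tripod, at distance $2|\re\int_p\lambda|$ from the centre. The legs point towards $0$, $\infty$ and $-1$.
\end{itemize}
Thus $\varphi$ is harmonic with Hopf differential $q$. This conclusion depends only on $\re\lambda$. It holds equally for any $q'\in Q$ on the same surface with the same zeros and $\re\sqrt{q'}=\re\sqrt q$.

\begin{lem}\label{unique}
The representation $\rho_q(X)$ is irreducible. For $q'$ as above, $\varphi$ is its only equivariant map that is harmonic for the complex structure of $q'$.
\end{lem}

\begin{proof}
Let $b$ be a Busemann function, or the distance to a point other than $\varphi(p)$. It increases at unit rate along at least two legs of the tripod at $\varphi(p)$. So $b\circ\varphi$ is subharmonic, and it is not harmonic at $p$.

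Suppose that the representation fixes an end, and let $b$ be its Busemann function. Then $dd^c(b\circ\varphi)$ descends to a non-zero positive exact measure on $S$, which is impossible.

Let $\varphi'$ be another equivariant harmonic map. Near a point where $\varphi\ne\varphi'$ we have
\[
d(\varphi,\varphi')=d(\varphi,m)+d(m,\varphi'),
\]
where $m$ is the midpoint of the two values at that point. By the maximum principle, $d(\varphi,\varphi')$ is constant. If the constant is positive, both terms are harmonic, which fails at a zero.
\end{proof}

\begin{lem}\label{inj}
Let $X$ and $X'$ have valuation $x(q)$. If $\rho_q(X)$ and $\rho_q(X')$ are conjugate, then $X=X'$. The centralizer of $\rho_q(X)$ is trivial.
\end{lem}

\begin{proof}
An isomorphism of the flat bundles carries $\varphi$ to $\varphi'$, by Lemma \ref{unique}. A trajectory that is not a ray crosses no ray, and $\varphi$ maps it onto the geodesic from $0$ to $\infty$. Along such trajectories the isomorphism is therefore multiplication by a section $d$ of $\mathcal N=\Hom(\M,\M')$. It has norm one and is parallel along each of them.

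Fix $r>0$ so that the discs of radius $2r$ around the zeros are embedded and disjoint. We show by induction on $k$ that $d$ is congruent modulo $T^{kr}$ to a parallel section of $\mathcal N$ equal to $1$ on $R$. For $k=0$ there is nothing to prove.

Take a short vertical segment outside the discs of radius $r$, with endpoints $s_0,s_1$ on such trajectories. Trivialize $\M$ along it by a unit vector, and $\M'$ by the image of this vector under $d(s_0)$. Let $H$ and $H'$ be the products of the matrices \eqref{stokes} along the segment. Their entries $\varepsilon_j$ and $\varepsilon'_j$ have valuation at least $2r$. By induction, $\varepsilon'_j=\varepsilon_j(1+O(T^{kr}))$. Flatness of the isomorphism gives
\[
H'=\operatorname{diag}(u,1)\,H\quad\text{in }PGL_2,\qquad u=d(s_1)/d(s_0).
\]
Comparing the ratios of the diagonal entries gives $u\equiv1$ modulo $T^{(k+1)r}$. So $d$ is parallel to this order outside the discs. It is also parallel inside them, since every trajectory leaves them.

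Now let the segment cross a ray from $p$ at distance $r$, with entry $\varepsilon_1$. Make it so short that all other crossings are at distance more than $2r$. Then
\[
H_{12}/\varepsilon_1=1+O(T^r),\qquad H'_{12}/\varepsilon'_1-H_{12}/\varepsilon_1=O(T^{(k+1)r}).
\]
Comparing $H_{12}/H_{22}$ with $H'_{12}/H'_{22}$ gives $\varepsilon_1'/\varepsilon_1\equiv1$ modulo $T^{(k+1)r}$. This says that the parallel section equals $1$ at $p$, and completes the induction. Letting $k\to\infty$ gives $X=X'$ and $d=1$.
\end{proof}

\section{Set-Up of the Geometry}\label{setup}

Non-abelian Hodge theory identifies $M$ with the smooth affine variety
\[
\Big\{(A_i,B_i)\in SL_2(\C)^{2g}:\ \prod[A_i,B_i]=-1\Big\}\Big/\!\!\Big/SL_2(\C).
\]
Each complex structure $C$ on $S$ gives a hyperK\"ahler structure $(I,J,K)$ on it, depending smoothly on $C$. Here $I$ comes from Higgs bundles and $J$ from the affine variety. We use the symplectic form $\omega=\omega_K$. It is the real part of Goldman's form, so it does not depend on $C$. The other choices of phase differ from this one by Hitchin's circle action. A \emph{disc} means a non-constant $K$-holomorphic disc.

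We use the following standard facts \cite{H87,H19}.

\begin{enumerate}
\item[(G1)] The circle action identifies $(M,K)$ with the affine variety $(M,J)$. By the maximum principle, discs with boundary in a compact set stay in a compact set, locally uniformly in $C$. There are no holomorphic spheres.

\item[(G2)] The Hitchin map is proper. For $q\in Q$ the fibre $L_q$ is a torsor under the Prym variety of $\Sigma$. It is special Lagrangian, and $H_1(L_q,\Z)=\Gamma$. We take the Hitchin map to be the constant multiple of the determinant for which
\[
\int_\beta(\omega_K-i\omega_J)=Z_{\partial\beta},\qquad\beta\in H_2(M,L_q).
\]
For fixed $C$, the functions $x$ and $y$ are the symplectic and complex affine coordinates on $B_0$. A disc with boundary class $\gamma$ has $y(\gamma)=0$ and area $x(\gamma)>0$.

\item[(G3)] Suppose that $q$ has one double zero and no other multiple zero. Then the critical points of the Hitchin map on $L_q$ form one compact orbit $O$, a torsor under the Prym variety of the normalized spectral curve. They are non-degenerate: transversally to $O$ the map is $(w_1,w_2)\mapsto w_1w_2$.
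\end{enumerate}

Let $\Delta$ be the set of differentials as in (G3), over all of Teichm\"uller space. It is connected. Indeed, $K_C^2$ is very ample, so the differentials vanishing twice at a point form a vector bundle over the universal curve.

Near a point of $\Delta$ there is a primitive vanishing class $\pm\gamma\in\Gamma$. The period $Z_\gamma$ is a local equation of $\Delta$, and the monodromy is $a\mapsto a\pm\langle a,\gamma\rangle\gamma$. The loop $e^{2\pi it}q$ sends $\gamma$ to $-\gamma$. Hence the double cover $\widetilde\Delta$ given by the choice of sign is also connected.

As a real integrable system, the Hitchin map has focus-focus type along $O$. The normal form of Miranda--Zung \cite{MiZ} applies, with no finite twisting since there are no hyperbolic components. It identifies a neighborhood $N$ of $O$ symplectically with a neighborhood of $\{0\}\times T^{6g-8}$ in $\C^2\times T^*T^{6g-8}$. The fibres become
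\begin{equation}\label{model}
\{|z_1|^2-|z_2|^2=s_1,\ \im(z_1z_2)=s_2\}\times\{\text{a constant section}\}.
\end{equation}

\section{Floer Theory and Family Floer Mirror}\label{floersec}

\subsection{Fukaya's Trick and Wall-Crossing}

We give $L_q$ the spin structure of its translation-invariant framing. By (G2), a generic fibre bounds no disc and is therefore unobstructed; compare \cite{SV}.

\begin{lem}\label{support}
If $U$ and $c$ are small, every disc on a fibre over $U$ has boundary class in $\Gamma_+$.
\end{lem}

\begin{proof}
A $C^1$-small compactly supported diffeomorphism carries $L_q$ to any nearby fibre $L_{q'}$ of the same Hitchin fibration. It pulls $\omega$ back to a form that still tames $K$. So the boundary class $\gamma$ of a disc on $L_q$ has positive area at every $q'$ in a neighborhood of uniform size. Since $x$ is a local coordinate on $B_0$, this gives $x(\gamma)\geq2c\|\gamma\|$ at $q$, for a uniform $c>0$. Now shrink $U$.
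\end{proof}

Fukaya's trick uses such diffeomorphisms to turn a path in $U$ into a path of tame almost complex structures for one fixed Lagrangian. The resulting pseudo-isotopies have the following properties.

\begin{thm}[\cite{Fu,Tu,Yu}]\label{floer}
For generic $q,q'\in U$ there is an automorphism of $\mathcal A$,
\[
\Phi_{q,q'}X_a=X_a\exp\Big(\sum_{\gamma\in\Gamma_+\setminus0}w_\gamma(a)X_\gamma\Big),\qquad w_\gamma\in\Hom(\Gamma,\C).
\]
It is independent of the auxiliary choices and satisfies the following.
\begin{enumerate}
\item $\Phi_{q',q''}\Phi_{q,q'}=\Phi_{q,q''}$.
\item Fix any path in $U$ from $q$ to $q'$. Then $w_\gamma=0$ unless $\gamma$ is a sum of boundary classes of discs along the path.
\item Suppose that $\gamma$ is not a sum of two or more such classes. Then $w_\gamma$ is Poincar\'e dual to the virtual cycle swept out by the boundaries of the discs of boundary class $\gamma$. This class is additive in the path. It is unchanged when the path and the tame almost complex structure are deformed, provided that $\gamma$ stays indecomposable and no such disc appears at the endpoints.
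\end{enumerate}
\end{thm}

The sources state this for a fixed fibration. The construction uses only the resulting paths and homotopies of tame almost complex structures, together with compactness. So by (G1) it applies to our family.

\subsection{Construction of the Family Floer Mirror}

Fix $C$. Cover $B_0$ by small polytopes $P_i$ in the coordinates $x$, and choose generic points $q_i\in P_i$. The family Floer mirror $\check X$ is glued from the domains
\[
\{X\in\Hom(\Gamma,\mathbb G_m)^{an}:\ \val X\in P_i\}
\]
by the maps $\Phi_{q_i,q_j}$ \cite[Theorem 1.3]{Yu}. The projection $\check\pi$ is the valuation. Over a point of $B_0$, the coordinate $X_\gamma$ is $T^{x(\gamma)}$ times the holonomy of a unitary local system on the fibre.

\subsection{Location of the Walls}

Modulo $E$, only finitely many hyperplanes in $U$ carry discs, by Lemma \ref{support}. So a wall point $q$ of class $\gamma$ has a well-defined \emph{jump}
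\[
\Phi_q=\lim\Phi_{q^-,q^+},
\]
where $q^\pm$ are generic and tend to $q$ from the sides $\pm y(\gamma)>0$. It involves only the monomials $X_{d\gamma}$ with $d>0$. Modulo $E$, each $\Phi_{q,q'}$ is an ordered product of jumps and their inverses, and the product around a loop in $U$ is trivial.

In particular, \emph{$\Phi_q$ is constant along any path on which $y$ is constant}. Indeed, modulo $E$ such a path meets no other hyperplane.

\begin{prop}\label{empty}
At an empty wall point, $\Phi_q$ is the identity.
\end{prop}

\begin{proof}
It suffices to find a path from $q$ with $y$ constant that reaches $x(\gamma)=0$. There the jump is trivial by Lemma \ref{support}.

Let $V$ be the vector field on $\Sigma\setminus R$ with $\lambda(V)=1$, and put $\alpha=\re\lambda$. Let $\mathcal V$ be the space of smooth real anti-invariant $1$-forms that equal a constant multiple of $\alpha$ near $R$. Suppose that some closed $\eta\in\mathcal V$ has $\inf\eta(V)>0$ and $\int_\gamma\eta<0$. Then the forms
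\[
(1-t)\alpha+t\eta+i\im\lambda,\qquad0\leq t\leq1,
\]
define flat structures with the same cone angles. They give the required path in $Q$.

Suppose that there is no such $\eta$. Then $\int_\gamma$ is non-negative on the closed forms with $\eta(V)\geq0$. Since $\alpha$ is an order unit, the Riesz extension theorem extends it to a functional on $\mathcal V$ with the same positivity. On forms vanishing near $R$, the extension is $\int\eta(V)\,d\mu$ for a finite $\sigma$-invariant positive measure $\mu$ on $\Sigma\setminus R$.

The functional vanishes on exact forms, so $\mu$ is invariant under $V$. It is therefore the product of arc length and a transverse measure $\nu$. Every trajectory is infinite and $\mu$ is finite, so $\nu$ has no atoms. Testing on Thom forms shows that the signed $\nu$-measure of a closed curve is, up to sign, its intersection number with $\gamma$.

Hence integrating $\nu$ gives a continuous function $\Sigma\setminus R\to\R/\Z$ that is constant on trajectories. Without saddle connections, the trajectories are dense. So the function is constant, $\nu=0$ and $\gamma=0$. This is a contradiction.
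\end{proof}

\begin{lem}\label{near}
Fix $q_*\in Q$, a function $F$ and a bound $E$. Let $q$ be a wall point close enough to $q_*$, at which $\Phi$ or $F$ jumps modulo $E$. Then $q$ is not empty. Its saddle connections and closed trajectories follow paths in $G(q_*)$, and they pass each intermediate zero on a side where the angle is $\pi$.
\end{lem}

\begin{proof}
The point $q$ is not empty by Proposition \ref{empty}, and its class has bounded area. By Lemma \ref{types}, its saddle connections and closed trajectories have bounded length. As $q\to q_*$ they subconverge to paths of the stated kind.
\end{proof}

\section{Family Floer Mirror of $M$}\label{mirror}

\subsection{Discs near a Nodal Fibre}

\begin{lem}\label{local}
Every point of $\Delta$ has a neighborhood and a constant $E_0>0$ with the following property. A disc of area less than $E_0$ on a fibre over this neighborhood lies in $N$, and its boundary is a multiple of the vanishing class $\gamma$. The same holds uniformly for a compact family of compatible almost complex structures that equal $K$ outside a compact set.
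\end{lem}

\begin{proof}
Outside a smaller neighborhood of $O$, the fibres have uniformly bounded geometry. By monotonicity, a disc of small area that leaves $N$ lies in a small ball meeting the fibre in a ball. It then has zero area, which is impossible. For a disc in $N$, the boundary lies in the kernel of $H_1(L_q\cap N)\to H_1(N)$. This kernel is $\Z\gamma$.
\end{proof}

Fix $d\geq1$, and consider the wall points near $\Delta$ with $y(\gamma)=0$ and $0<x(\gamma)<E_0/d$. By Lemma \ref{local}, no other wall affects the first $d$ coefficients of their jumps. These coefficients are therefore locally constant along $\widetilde\Delta$.

\begin{lem}\label{first}
The first coefficient is $w_\gamma=\epsilon\langle\,\cdot\,,\gamma\rangle$, with one sign $\epsilon=\pm1$ on all of $\widetilde\Delta$.
\end{lem}

\begin{proof}
Since $\widetilde\Delta$ is connected, it suffices to compute at one point. In the model \eqref{model}, move $(s_1,s_2)$ along a small semicircle in $s_1\geq0$, keeping the section fixed. The area of $\gamma$ is proportional to $s_1$, so it vanishes at both ends. The path crosses the wall of $\gamma$ once algebraically. By Theorem \ref{floer}(3) and Lemma \ref{local}, we may replace $K$ by a compatible structure that is the standard product structure on $N$.

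The discs in the model are found as in \cite{Au}. The second component of a disc is constant. The harmonic function $\im(z_1z_2)$ is constant, and so is $z_1z_2$. If $z_1z_2\neq0$, then $z_1$ has no zero and has constant modulus on the boundary, so the map is constant. Hence $s_2=0$. The discs of class $\gamma$ are
\[
\{|z_1|^2\leq s_1,\ z_2=0\}\times\{\text{point}\}.
\]

These discs are regular in the family. Indeed, the variation of $z_1z_2$ is holomorphic, vanishes at the centre, and has constant imaginary part on the boundary. It is therefore zero. So the kernel of the linearized problem consists only of reparametrizations and translations of the torus, and it has the expected dimension.

The boundaries sweep out the hypersurface $H=\{\re(z_1z_2)=0\}$ once. The monodromy of the model is $a\mapsto a\pm(a\cdot H)\gamma$. Comparing with the monodromy on $\Gamma$ gives $a\cdot H=\pm\langle a,\gamma\rangle$.
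\end{proof}

\subsection{Simple Walls}

We use the theorem of Hubbard--Masur \cite{HM}. Let $\F$ be a measured foliation. Every complex structure $C$ carries a unique holomorphic quadratic differential $q_\F(C)$ whose horizontal foliation is Whitehead equivalent to $\F$, and it depends continuously on $C$. Where $q_\F(C)$ lies in $Q$, its periods $y$ are locally constant.

\begin{prop}\label{simple}
At a simple wall point of class $\gamma$ we have $\Phi_q=\K_\gamma$.
\end{prop}

\begin{proof}
\emph{Step 1: moving to $\Delta$.} Let $\F$ be the foliation of $q$, and let $\F_0$ be obtained by collapsing the saddle connection. Then $\F_0$ has no saddle connection, so it is minimal. It is the horizontal foliation of some differential. To see this, choose a simple closed transversal. Give each returning leaf segment length $1$, and each segment from a singularity to the transversal length $1/2$.

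Join the complex structure of $q$ to that of this differential by a path $C_t$. Stop at the first time that $q_\F(C_t)$ leaves $Q$. We obtain a path with $y$ constant that converges to a point of $\Delta$. The vanishing class there has $y=0$, so it is $\gamma$. The jump is constant along the path.

Since $\widetilde\Delta$ is connected, we draw two conclusions. All simple walls have first coefficient $\epsilon\langle\,\cdot\,,\gamma\rangle$. The first order at which the jump differs from $\K_\gamma$, if there is one, is the same for all of them.

\emph{Step 2: a pentagon.} Take a differential with one triple zero, all other zeros simple, and no saddle connection. Let $\F$ now be its foliation. The differentials outside $Q$ with this foliation form countably many families of real dimension less than $6g-6$. So $q_*=q_\F(C)$ lies in $Q$ for almost every $C$. The graph $G(q_*)$ is a path with two edges. Label their classes so that $\langle\gamma_2,\gamma_1\rangle=1$.

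By Lemma \ref{near}, there are five walls near $q_*$ modulo $E$, all simple. Four are the halves of $\{y(\gamma_1)=0\}$ and $\{y(\gamma_2)=0\}$. The fifth has class $\gamma_1+\gamma_2$ and lies in $y(\gamma_1)>0>y(\gamma_2)$. Consistency around $q_*$ gives
\[
\Phi_1\Phi_2=\Phi_2'\Phi_{12}\Phi'_1 .
\]
Setting $X_{\gamma_2}=0$ gives $\Phi_1=\Phi_1'$, and likewise $\Phi_2=\Phi_2'$.

\emph{Step 3: rigidity.} For $w\in\Hom(\Gamma,\C)$, let $\partial_wX_a=w(a)X_a$. Then
\[
[X_\beta\partial_w,X_{\beta'}\partial_{w'}]=X_{\beta+\beta'}\big(w(\beta')\partial_{w'}-w'(\beta)\partial_w\big).
\]
The term of class $\gamma_1+\gamma_2$ in the consistency relation gives $\epsilon^2=\epsilon$. So $\epsilon=1$.

Suppose that the jumps first differ from $\K$ at order $d\geq2$. Discard all classes $i\gamma_1+j\gamma_2$ with $i>d$ or $j>1$. Then
\[
\Phi_2=\K_{\gamma_2},\qquad\Phi_{12}=\K_{\gamma_1+\gamma_2},\qquad\Phi_1=\K_{\gamma_1}\exp(X_{d\gamma_1}\partial_w),
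\]
with $w\neq0$. By \eqref{pent}, the last exponential commutes with $\K_{\gamma_2}$. Therefore
\[
w(\gamma_2)\,\langle\,\cdot\,,\gamma_2\rangle=d\,\langle\gamma_1,\gamma_2\rangle\,w .
\]
Evaluating at $\gamma_2$ gives $w(\gamma_2)=0$, and then $w=0$. This is a contradiction.
\end{proof}

\subsection{Cylindrical Walls}

\begin{prop}\label{cyl}
Let $q$ be a cylindrical wall point of class $\gamma$, whose cylinder has class $\delta$. Then $\Phi_qF(q^-)=F(q^+)$ for every $F$. If both boundary circles are closed saddle connections, then $\Phi_q=\Cy_\delta$. Otherwise $\Phi_q=\K_\gamma^2\Cy_\delta$.
\end{prop}

\begin{proof}
Keep the complement of the cylinder fixed and let its height tend to zero. Choose the final twist so that no two zeros meet. This gives a path in $\{y(\gamma)=0\}$ ending at a point $q_*\in Q$. All but countably many of its points are wall points of class $\gamma$.

While the height is positive, no new saddle connection appears. By Lemma \ref{near}, no other wall meets this part of the path modulo $E$. So $\Phi_q$ and $F(q^\pm)$ are constant along it, and we may take $q$ close to $q_*$.

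The graph $G(q_*)$ is a circle. Call a zero on it \emph{upper} or \emph{lower} according to the boundary circle it came from. A nearby trajectory that follows the circle passes below the upper zeros and above the lower ones. After rotating the picture by $\pi$ if necessary, there is exactly one upper zero. Let $\gamma_1$ be the class of the edge on its left and $\gamma_2$ the class of the edge on its right. By Lemma \ref{types} there are two cases.
\begin{enumerate}
\item[(a)] There is one lower zero. Then $\langle\gamma_2,\gamma_1\rangle=2$ and $\delta=\gamma_1+\gamma_2$.
\item[(b)] There are two. Then $\langle\gamma_2,\gamma_1\rangle=1$, the third edge has class $\gamma=\gamma_1+\gamma_2$, and $\delta=2\gamma$.
\end{enumerate}

Consider a nearby trajectory that follows at least two edges. It follows the edge $\gamma_1$ or the edge $\gamma_2$, and passes one of the endpoints of that edge. Hence $y(\gamma_1)>0$ or $y(\gamma_2)<0$. Its class is a positive combination of $\gamma_1$ and $\gamma_2$, so it occurs only in the quadrant $y(\gamma_1)>0>y(\gamma_2)$. A closed trajectory following the circle has class $\delta$.

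Thus, modulo $E$, a small loop around $q_*$ through $q$ meets exactly one cylindrical wall, namely at $q$. At all its other walls, $\Phi$ and $F$ have the same jump, by Lemma \ref{flip} and Proposition \ref{simple}. The product of the Floer jumps is trivial, and $F$ is single-valued. So $\Phi_qF(q^-)=F(q^+)$.

The same loop computes $\Phi_q$. In case (a), it is the middle factor when $\K_{\gamma_1}\K_{\gamma_2}$ is factored in the opposite order of slopes. By \eqref{kron} this factor is $\Cy_\delta$. In case (b), it is the middle factor of
\[
\K_{\gamma_1}\K_\gamma\K_{\gamma_2}=\K_\gamma\,(\K_{\gamma_1+\gamma}\K_{\gamma_2})\,\K_\gamma\K_{\gamma_1},
\]
where we used \eqref{pent} twice. Apply \eqref{kron} to the bracket. Conjugation by $\K_\gamma$ preserves the subgroups of slopes strictly on either side of $\gamma$. So the middle factor is $\K_\gamma\Cy_{2\gamma}\K_\gamma$.
\end{proof}

Propositions \ref{empty}, \ref{simple} and \ref{cyl} prove Theorem \ref{discs}.

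\subsection{Comparison with the $PGL_2$ Character Variety}

\begin{proof}[Proof of Theorem \ref{main}]
We have shown that $\Phi_qF(q^-)=F(q^+)$ at every wall point. Any two generic points of $U$ are joined by a path that, modulo $E$, meets the walls only at finitely many wall points. Hence
\[
\Phi_{q,q'}F(q)=F(q')
\]
for every regular function $F$ on $\Y$. The maps defined by $\rho_{q_i}$ on the charts therefore glue to an analytic map $\Psi:\check X\to\Y^{an}$.

Let $\xi$ be a $\Bbbk$-point over $q_0\in B_0$. Add to $\im\lambda$ a small closed anti-invariant form vanishing near $R$. For a suitable choice this gives a generic $q\in U$ with the same zeros and the same $\re\lambda$ as $q_0$. Using the transition map to the chart at $q$, we have $\Psi(\xi)=\rho_q(X)$ with $\val X=x(q)$. By Lemma \ref{unique}, this representation is irreducible and has a unique equivariant harmonic map for $C$. Its Hopf differential is $q_0$.

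Suppose that $\Psi(\xi)=\Psi(\xi')$. The two representations are irreducible, so they are conjugate. Their Hopf differentials agree, so $\xi$ and $\xi'$ lie in the same fibre. Lemma \ref{inj} then gives $\xi=\xi'$. Thus $\Psi$ is injective on $\Bbbk$-points for every $\Bbbk$.

The centralizers are trivial by Lemma \ref{inj}. So $\Y$ is smooth of dimension $6g-6$ along the image, and $\check X$ is smooth of the same dimension. After extending scalars, an injective map between such spaces is finite and flat near each rational point. In characteristic zero its local degree is the number of points in a general nearby fibre, which is one. Hence $\Psi$ is \'etale and universally injective. It is therefore an open embedding.
\end{proof}

\section{Further Remarks}

The variety $\Y$ does not depend on $C$. The complex structure enters only through the dual fibration, as it does for $M$ itself.

The Hopf differential also makes sense for representations outside $\Psi(\check X)$, so it provides a natural extension of $\check\pi$ over the discriminant. By Theorem \ref{main}, each fibre of $\check\pi$ is open and closed in the set of representations with the given Hopf differential. We have not identified the representations over the discriminant with objects supported on singular Hitchin fibres.

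Genus two is excluded because Lemma \ref{types} fails there: the hyperelliptic involution produces pairs of saddle connections with the same class. Our method also does not treat higher rank, where varying $C$ no longer makes $x$ and $y$ independent.

\appendix
\section{Proof of Lemma \ref{types}}

Suppose that $G=G(q)$ has $m\geq1$ edges. Call a component of $S\setminus G$ \emph{oriented} if $\sqrt q$ is single-valued on it. Such a component contains no zero. Let $r$ be the number of oriented components, and let $\widetilde G\subset\Sigma$ be the preimage of $G$. With real coefficients, the anti-invariant part of the exact sequence of $(\Sigma,\widetilde G)$ is
\[
0\to\R^r\to\R^m\to\Gamma\otimes\R .
\]
The image has rank one, so $m=r+1$.

Let $s(P)$ be the number of sides of edges on the boundary of a component $P$. If $P$ is oriented, the signed lengths of these sides sum to zero, so $s(P)\geq2$. Counting all $2m$ sides gives
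\begin{equation}\label{count}
\sum_{P\text{ oriented}}(s(P)-2)+\sum_{P\text{ not oriented}}s(P)=2 .
\end{equation}
A corner of $P$ has angle $\pi$, $2\pi$ or $3\pi$. The sign of the sides changes exactly at the corners of angle $2\pi$. A boundary circle all of whose corners have angle $\pi$ bounds a cylinder. In particular, every loop in $G$ bounds a cylinder.

There is at most one cylinder. Changing the height of a cylinder of class $\delta$ changes $y$ by a multiple of $\langle\,\cdot\,,\delta\rangle$. With two cylinders of proportional classes, we could change both heights without changing any period.

Let $P$ be oriented, not a cylinder, and with $s(P)=2$. Its boundary is then one circle with two corners of angle $2\pi$. The other side of this bigon bounds the cylinder, and raises its number of sides by one. So each oriented component other than the cylinder accounts for at least $1$ in \eqref{count}. Let $k\leq2$ be the number of these components.

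Suppose that all components are oriented. Then all $4g-4\geq8$ zeros lie on $G$, while $m\leq4$. So $G$ consists of four disjoint edges. Then there is no cylinder and $m=k+1\leq3$, a contradiction. Hence some component is not oriented, and $k\leq1$.

If there is no cylinder, there is no loop, so every boundary circle has at least two sides. Then \eqref{count} gives $k=0$ and $m=1$. This is the simple type.

If there is a cylinder and $k=0$, then $m=2$ and the cylinder has at most three sides. One of its boundary circles is a loop. The other has at most two sides and only corners of angle $\pi$. With two edges available, it must be a second, disjoint loop.

If there is a cylinder and $k=1$, then $m=3$ and the non-oriented component has one side. Let $P$ be the remaining component. If $s(P)=2$, the cylinder is bounded by a loop and a bigon, as stated. Otherwise $s(P)=3$, and the cylinder is bounded by two loops. The outer side of one loop bounds the non-oriented component. The outer side of the other bounds $P$, so the third edge is attached to this loop and has a free end. The boundary of $P$ then has corners $\pi,3\pi,\pi$ and no change of sign. This is impossible.

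Finally, a saddle connection with distinct endpoints lifts to a simple closed curve, so its class is primitive. A closed trajectory lifts to two disjoint simple closed curves, so its class has divisibility at most two. A closed saddle connection has the class of the cylinder it bounds. \qed

\end{document}
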